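\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\qed}{\hfill\rule{1ex}{1ex}}
\newenvironment{proof}[1][Proof]{\noindent{\bf #1:}}{\qed\medskip}
\newcommand{\Kt}[1]{K_{#1}^{(3)}}

\title{Maximal and Maximum Independent Sets\\ in Hypergraphs of Rank Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $m(H)$ denote the number of maximal independent sets in a hypergraph $H$ with $n$ vertices. Moon and Moser showed that $m(H)\le 3^{n/3}$ when $H$ is a graph. For $3$-uniform hypergraphs, a construction of Tomescu from 1981 gives $10^{n/5}\approx1.5849^n$ such sets, while a theorem of Lonc and Truszczy\'nski gives an upper bound of about $1.6702^n$. We prove that $m(H)\le10^{n/5}$ whenever all edges have at most three vertices, and we characterize the case of equality. The same bound is sharp for maximum independent sets.
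\end{abstract}

\section{Introduction and preliminary lemmas}

A {\em hypergraph\/} $H=(V,E)$ consists of a finite set $V$ and a family $E$ of nonempty subsets of $V$, called edges. Its {\em rank\/} is the largest size of an edge. A set of vertices is {\em independent\/} if it contains no edge, and we write $m(H)$ for the number of independent sets that are maximal under inclusion. By complementation, $m(H)$ is also the number of minimal transversals of $H$.

For graphs, the problem of maximizing $m$ was posed by Erd\H{o}s and Moser and has the following answer.

\begin{theorem}[Moon and Moser~\cite{mm}]\label{mm}
If $G$ is a graph with $n$ vertices then $m(G)\le3^{n/3}$, with equality if and only if $G$ is a disjoint union of triangles.
\end{theorem}

Exact results are now known for many families of graphs. They include trees (Wilf~\cite{wilf}), connected graphs (F\"uredi~\cite{fur}; Griggs, Grinstead, and Guichard~\cite{ggg}), and connected graphs with a bounded number of cycles (Sagan and Vatter~\cite{sv}, who also treat maximum independent sets). Once edges of size three are allowed, however, even the exponential growth rate in the unrestricted problem has been unknown.

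Let $\Kt{s}$ be the hypergraph of all triples on $s$ vertices. We use $\uplus$ for disjoint union and $tH$ for the union of $t$ disjoint copies of $H$. The maximal independent sets of $\Kt5$ are its ten pairs, so $\frac n5\Kt5$ has $10^{n/5}$ maximal independent sets. This construction, and the conjecture that it has the largest possible growth rate, go back to Tomescu~\cite{tom}. The best published upper bound that we know of is the following.

\begin{theorem}[Lonc and Truszczy\'nski~\cite{lt}]
If $H$ is a $3$-uniform hypergraph with $n$ vertices then $m(H)\le c^n$, where $c\approx1.6702$.
\end{theorem}

Cochefert, Couturier, Gaspers, and Kratsch~\cite{ccgk} gave an algorithm that lists these sets in time $O(1.6755^n)$ for rank three. Tripartite hypergraphs are studied in~\cite{bbkk}, and the open problem is restated in~\cite{bgh}. We prove that Tomescu's construction is optimal.

\begin{theorem}\label{main}
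Let $H$ be a hypergraph of rank at most $3$ with $n\ge1$ vertices. Then
$$
m(H)\le10^{n/5},
$$
with equality if and only if $5$ divides $n$ and the inclusion-minimal edges of $H$ form a copy of $\frac n5\Kt5$.
\end{theorem}

We bound the number of maximal independent sets by showing that a random process produces each of them with large probability. This way of counting is borrowed from the Satisfiability Coding Lemma of Paturi, Pudl\'ak, and Zane~\cite{ppz}. The process is a variant of the random greedy algorithm (see, for example,~\cite{bb}), and our use of numerical weights is in the spirit of the measure and conquer method~\cite{fgk}.

For graphs the idea takes only a few lines. Scan the vertices in random order, and keep each one that has no neighbor among those already kept. Given a maximal independent set $I$, assign each vertex outside $I$ to one of its neighbors in $I$, and say that $u\in I$ receives $d_u$ vertices. If every $u$ precedes the vertices assigned to it, then the result is $I$. This has probability $\prod_u(1+d_u)^{-1}\ge3^{-n/3}$, which gives the bound in Theorem~\ref{mm}.

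In rank three the same algorithm can produce a set with probability below $10^{-n/5}$; an example appears in Section~\ref{sec-maximum}. So we change it, making a vertex less likely to be chosen when it would exclude some other vertex for a second time. In Section~\ref{sec-one} we bound the probability of each set under the new process. That bound contains an error term, and in Section~\ref{sec-all} an exchange argument shows that the error is at most zero on average. Section~\ref{sec-maximum} deals with maximum independent sets and some applications. All the numerical inequalities below can be checked with a pocket calculator.

The rest of this section describes the process. Deleting an edge that contains another edge does not change $m(H)$. Neither does deleting a vertex that is an edge by itself, together with the edges through it. We therefore assume, until the end of Section~\ref{sec-all}, that $H$ is {\em reduced\/}: every edge has size $2$ or $3$, and no edge contains another. We write $A+x$ and $A-x$ for $A\cup\{x\}$ and $A\setminus\{x\}$. Logarithms are natural.

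Let $A$ be an independent set and $v\notin A$. A {\em blocker\/} of $v$ in $A$ is a subset of $A$ of the form $e-v$, where $e$ is an edge containing $v$. If $v$ has no blocker in $A$ then it is {\em free\/} at $A$. For a free vertex $x$, we say that $v$ {\em delays\/} $x$ at $A$ if $v$ has exactly one blocker in $A$ and more than one in $A+x$. Put
$$
r_A(x)=\left\{\begin{array}{ll}
1&\mbox{if no vertex delays $x$,}\\
11/12&\mbox{if exactly one vertex delays $x$,}\\
5/6&\mbox{if at least two vertices delay $x$,}
\end{array}\right.
$$
and let $R_A$ be the sum of $r_A(x)$ over all free $x$. The process starts with $A=\emptyset$. As long as there are free vertices it adds one of them to $A$, choosing $x$ with probability $r_A(x)/R_A$. It ends at a maximal independent set, and we let $p(I)$ be the probability that this set is $I$. The numbers $p(I)$ sum to $1$, so the inequality of arithmetic and geometric means gives
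\begin{equation}\label{amgm}
\log m(H)\le\frac1{m(H)}\sum_I-\log p(I),
\end{equation}
where the sum is over all maximal independent sets.

For a function $\Phi$ on the subsets of $I$, write $\Delta_u\Phi(A)=\Phi(A)-\Phi(A+u)$.

\begin{lemma}[Potential Lemma]\label{potential}
Let $I$ be a maximal independent set, and let $\Phi$ be a real function on the subsets of $I$ with $\Phi(I)\ge0$. Suppose that for every proper subset $A$ of $I$ there are positive numbers $\beta_u$ such that
\begin{equation}\label{drift}
\sum_{u\in I\setminus A}\beta_u\left(1+\Delta_u\Phi(A)+\log\frac{r_A(u)}{\beta_u}\right)\ge R_A.
\end{equation}
Then $-\log p(I)\le\Phi(\emptyset)$. This inequality is strict if~(\ref{drift}) is strict for $A=\emptyset$.
\end{lemma}
\begin{proof}
Let $p_A$ be the probability of ending at $I$ when the process is started from $A$. We show that $p_A\ge e^{-\Phi(A)}$ by downward induction on $|A|$. This is clear for $A=I$. Otherwise every $u\in I\setminus A$ is free, and
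$$
p_A=\frac1{R_A}\sum_{u\in I\setminus A}r_A(u)\,p_{A+u}\ge\frac{e^{-\Phi(A)}}{R_A}\sum_{u\in I\setminus A}r_A(u)\,e^{\Delta_u\Phi(A)}.
$$
Since $e^z\ge1+z$, each term of the last sum is at least the corresponding term in~(\ref{drift}). Both assertions follow.
\end{proof}

\section{The probability of one set}\label{sec-one}

In this section we fix a maximal independent set $I$ and build a function $\Phi$ for it. Throughout, $A$ is a subset of $I$ and $u$ is a vertex of $I\setminus A$. We use the constants
$$
\lambda=\frac{\log10}5=0.460517\ldots,\qquad
\alpha=\frac{\log4-\lambda}3=0.308592\ldots,\qquad
\kappa=0.0704.
$$

Call $v\notin I$ {\em simple\/} if it has exactly one blocker in $I$ and that blocker is a pair. Otherwise call $v$ {\em special}. Let $M=M_I$ be the multigraph on $I$ in which each simple vertex is regarded as an edge joining the two vertices of its blocker. For example, if $H=\frac n5\Kt5$ then $M$ is a disjoint union of triple edges. Let $d(u)$ be the degree of $u$ in $M$, and let $\mu_{uw}$ be the number of edges between $u$ and $w$. Among the edges at $u$, let $k_u$ have their other end in $A$, and let $j_u=d(u)-k_u$.

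There are three kinds of special vertex $v$.
\begin{enumerate}
\item[(a)] Some blocker of $v$ in $I$ is a singleton. We choose one such blocker $\{z\}$ and call $z$ the {\em center\/} of $v$.
\item[(b)] The blockers of $v$ in $I$ are two or more pairs with a common vertex $z$. Again $z$ is the {\em center\/} of $v$, and the other vertices of these pairs are the {\em leaves}.
\item[(c)] The blockers of $v$ in $I$ are pairs with no common vertex. They form a graph $B_I(v)$, which contains a triangle or two disjoint edges.
\end{enumerate}
From the definitions we get the following fact, which will be needed in Section~\ref{sec-all}.
\begin{enumerate}
\item[($*$)] Suppose that $a\in I$ is not the center of any vertex. If $v\notin I$ has no blocker in $I-a$, then $v$ is simple and is an edge of $M$ at $a$.
\end{enumerate}

The function $\Phi$ will have one term for each vertex of $H$ and one for each of certain pairs of edges of $M$. We take the special vertices first. Call a pair $(\xi,\rho)$ of nonnegative numbers {\em ordinary\/} if
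$$
\rho\le2.5(e^\xi-1)\qquad\mbox{and}\qquad\rho\le2.72\,\xi.
$$
Call it {\em central\/} if it is one of
$$
(0.2061,\ 0.572),\qquad(0.3076,\ 0.9),\qquad(0.337,\ 1).
$$
For these three pairs $3\xi-\rho$ equals $0.0463$, $0.0228$, $0.011$, and $3.5\xi-\rho$ equals $0.14935$, $0.1766$, $0.1795$. Every ordinary or central pair satisfies
\begin{equation}\label{pairs}
\rho\le2.5(e^\xi-1)\qquad\mbox{and}\qquad\rho\le3\xi.
\end{equation}

\begin{lemma}\label{special}
For each special vertex $v$ there is a nonnegative function $\psi_v$ on the subsets of $I$, and for each $A$ and $u$ there is a pair $(\xi_{vu},\rho_{vu})$, with the following properties. The pair is central if $u$ is the center of $v$ and is ordinary otherwise. Moreover,
\begin{enumerate}
\item[(1)] $\Delta_u\psi_v(A)\ge\xi_{vu}$, and if $v$ delays $u$ at $A$ then $\Delta_u\psi_v(A)\ge\xi_{vu}+\kappa$;
\item[(2)] if $v$ is free at $A$ then $\sum_u\rho_{vu}\ge1$;
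\item[(3)] the {\em saving} $\epsilon_I(v):=\lambda-\psi_v(\emptyset)$ is positive. If $v$ is of kind (c) and $B_I(v)$ contains $2K_2$, $P_3\uplus K_2$, $3K_2$, or $4K_2$, then the saving exceeds $0.023$, $0.076$, $0.118$, or $0.157$, respectively.
\end{enumerate}
Here $P_3$ is the path on three vertices.
\end{lemma}
\begin{proof}
Pairs that are not mentioned below are $(0,0)$. The pairs that we claim to be ordinary can be checked using $e^\xi-1\ge\xi+\xi^2/2$. Let $\chi(A)$ be $\kappa$ if $v$ has at most one blocker in $A$, and $0$ otherwise. Then $\Delta_u\chi(A)\ge0$, and $\Delta_u\chi(A)=\kappa$ when $v$ delays $u$.

Suppose that $v$ is of kind (a), with center $z$. Let $\psi_v(A)=0.337+\chi(A)$ if $z\notin A$, and $\psi_v(A)=\chi(A)$ if $z\in A$. Give $z$ the pair $(0.337,1)$. All three conditions hold.

Suppose next that $v$ is of kind (b), with center $z$, and let $\ell$ be the number of leaves in $A$. We define $\psi_v$ and the pairs by the following table, in which pairs are given only to leaves outside $A$.
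$$
\begin{array}{cc|c|c|l}
&&\psi_v(A)&\mbox{pair of }z&\mbox{pairs of leaves}\\
\hline
z\notin A&\ell=0&0.4605&(0.2061,\,0.572)&(0.0825,\,0.214)\mbox{ for two leaves}\\
z\notin A&\ell=1&0.378&(0.3076,\,0.9)&(0.041,\,0.1)\mbox{ for one leaf}\\
z\notin A&\ell\ge2&0.337&(0.337,\,1)&\\
z\in A&\ell=0&0.2544&&(0.184,\,0.5)\mbox{ for two leaves}\\
z\in A&\ell=1&0.0704&&\\
z\in A&\ell\ge2&0&&
\end{array}
$$
Each listed $\xi$ is the corresponding decrease of $\psi_v$. The vertex $v$ is free in the first four rows, and in each of them the numbers $\rho$ sum to $1$. It can delay $u$ only in the fifth row, with $u$ a leaf, and then $\Delta_u\psi_v(A)=\kappa$. Finally, $0.4605<\lambda$.

Now suppose that $v$ is of kind (c), and let $F$ be a subgraph of $B_I(v)$ having at least one edge. We will take $\psi_v=L+\chi$, where $L(A)=0$ if $A$ contains an edge of $F$, and $\xi_{vu}=\Delta_uL(A)$. One choice of $L$ is as follows. Add each vertex of $F$ outside $A$ at an independent exponential time of mean $1$, and let $L(A)$ be $0.4$ times the expected time until some edge of $F$ is present. Then $\xi_{vu}\ge0$. If $A$ contains no edge of $F$, conditioning on the first vertex added gives $\sum_u\xi_{vu}=0.4$. So (1) and (2) hold with $\rho_{vu}=2.5\,\xi_{vu}$. Also
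$$
L(\emptyset)=0.4\int_0^1\pi_F(q)\,\frac{dq}q,
$$
where $\pi_F(q)$ is the probability that no edge of $F$ survives when each vertex is deleted independently with probability $q$. We obtain the following values.
$$
\begin{array}{c|c|c|c}
F&\pi_F(q)&\mbox{integral}&\lambda-L(\emptyset)-\kappa\\
\hline
K_3&3q^2-2q^3&5/6&0.0567\ldots\\
2K_2&(2q-q^2)^2&11/12&0.0234\ldots\\
P_3\uplus K_2&(q+q^2-q^3)(2q-q^2)&47/60&0.0767\ldots\\
4K_2&(2q-q^2)^4&163/280&0.1572\ldots
\end{array}
$$
For $F=3K_2$ we use a slightly better $L$. If $A$ contains no edge of $F$ and meets exactly $i$ of them, take the following.
$$
\begin{array}{c|c|c|c}
i&L(A)&\mbox{pair of $u$ in an edge met by }A&\mbox{pair of any other $u$ in }F\\
\hline
0&0.272&&(0.067,\,1/6)\\
1&0.205&(0.205,\,0.55)&(0.045,\,0.1125)\\
2&0.16&(0.16,\,0.42)&(0.034,\,0.08)\\
3&0.126&(0.126,\,1/3)&
\end{array}
$$
In each row the $6-i$ numbers $\rho$ sum to $1$, and the saving is $\lambda-0.272-\kappa=0.1181\ldots$. Among those of the five graphs $F$ that occur in $B_I(v)$, we use the one with the largest saving. This gives (3).
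\end{proof}

We turn to the vertices of $I$. Call $u$ {\em regular\/} if $2\le d(u)\le4$ and $u$ is not the center of any vertex. The {\em type\/} of a regular vertex is the partition of $d(u)$ formed by the nonzero numbers $\mu_{uw}$. A {\em fork\/} at $a\in I$ is a pair of edges $v_1=ab_1$, $v_2=ab_2$ of $M$ with $b_1\ne b_2$.

For each regular $u$ we define a function $\phi_u$ and {\em select\/} some forks at $u$, as in the next table. A dash marks a value of $k_u$ that cannot occur.
$$
\begin{array}{c|rrrrr|c}
&\multicolumn{5}{c|}{10^4\phi_u(k)}&\\
\mbox{type}&k=0&1&2&3&4&\mbox{selected forks}\\
\hline
(2)&0&\mbox{--}&210&&&\mbox{none}\\
(1,1)&50&165&210&&&\mbox{the only one}\\
(3)&0&\mbox{--}&\mbox{--}&0&&\mbox{none}\\
(2,1)&104&140&135&0&&\mbox{both}\\
(1,1,1)&147&181&135&0&&\mbox{all three}\\
(4)&0&\mbox{--}&\mbox{--}&\mbox{--}&-585&\mbox{none}\\
\mbox{other, $d(u)=4$}&78&9&-118&-280&-585&\mbox{any two}
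\end{array}
$$
If $u$ is not regular we select no forks at $u$, and we put $\phi_u(k)=0$ when $d(u)\le4$ and $\phi_u(k)=-0.01k$ when $d(u)\ge5$. We divide $\phi_u(0)$ equally among the selected forks at $u$, and call each share the {\em debt\/} of that fork. Note that every debt is at most $0.0052$, and that each edge of $M$ lies in at most two selected forks at each of its ends.

Given $A$, call a family of weights $\beta_u$ {\em admissible\/} if
\begin{equation}\label{admissible}
2.5\le\beta_u\le4,\qquad\beta_u\ge3\mbox{ when }k_u\ge1,\qquad\beta_u\le3.6\mbox{ when }j_u\ge1.
\end{equation}
Put $\xi_u=\sum_v\xi_{vu}$ and $\rho_u=\sum_v\rho_{vu}$, summing over the special vertices, and define
\begin{align*}
\sigma(\beta,k,j)&=\beta\bigl(1+\lambda+k\alpha+j(\lambda-\alpha)-\log\beta\bigr)-1-k-j/2,\\
\tau_u&=\sigma(\beta_u,k_u,j_u)+\beta_u\xi_u-\rho_u,\\
T_u&=\tau_u+\beta_u\phi_u(k_u)+\sum_w\beta_w\bigl(\phi_u(k_u)-\phi_u(k_u+\mu_{uw})\bigr).
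\end{align*}
The last sum is over the neighbors $w$ of $u$ in $M$ that lie outside $A$.

\begin{lemma}\label{vertex}
For every proper subset $A$ of $I$ there are admissible weights such that $T_u\ge0$ for all $u$. If $A=\emptyset$ and there are no special vertices, then $T_u>0$ unless $u$ has type $(3)$.
\end{lemma}
\begin{proof}
Write $k=k_u$ and $j=j_u$. Each $w$ in the sum defining $T_u$ has $j_w\ge1$. So it suffices to choose $\beta_u$ satisfying~(\ref{admissible}) in such a way that $T_u\ge0$ for all values $\beta_w\in[2.5,3.6]$. Direct calculation gives $\sigma(2.72,0,2)\ge0.0773$, $\sigma(4,3,0)=0$, $\sigma(4,4,0)\ge0.2343$, and
\begin{align*}
\sigma(3,k,j)&\ge\phantom{-}0.08571-0.07423k-0.04423j,\\
\sigma(3.5,k,j)&\ge-0.27287+0.08007k+0.03173j,\\
\sigma(3.6,k,j)&\ge-0.35351+0.11093k+0.04692j.
\end{align*}
By~(\ref{pairs}), every term $\beta_u\xi_{vu}-\rho_{vu}$ is nonnegative if $\beta_u\ge3$. When $u$ is not a center, this already holds for $\beta_u\ge2.72$.

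Whenever $(k,j)=(0,3)$ we take $\beta_u=\beta^*:=\min\{2.5e^{\xi_u},\,3.6\}$, and we claim that then $\tau_u\ge0$. Note that $\lambda+3(\lambda-\alpha)=\log2.5$. If $\beta^*=2.5e^{\xi_u}$, it follows from this and~(\ref{pairs}) that
$$
\tau_u=2.5(e^{\xi_u}-1)-\rho_u\ge\sum_v\bigl(2.5(e^{\xi_{vu}}-1)-\rho_{vu}\bigr)\ge0.
$$
Otherwise $\xi_u>\log1.44>0.364$, and $\tau_u\ge\sigma(3.6,0,3)+0.6\,\xi_u>-0.213+0.218>0$.

If $d(u)\le1$, take $\beta_u=3$. Then $T_u\ge\sigma(3,k,j)>0$. If $d(u)\ge5$, take $\beta_u=3.6$. Then
$$
T_u\ge\sigma(3.6,k,j)-0.036k+0.025j\ge-0.35351+0.0719(k+j)>0.
$$

Now let $u$ be a center with $2\le d(u)\le4$. Here $T_u=\tau_u$, and at least one of the pairs $(\xi_{vu},\rho_{vu})$ is central. We have already dealt with $(k,j)=(0,3)$. For $(0,2)$, the weight $3$ gives $\tau_u\ge-0.003+0.011$. For $(1,1)$, if the first central pair occurs then the weight $3$ gives $\tau_u\ge-0.033+0.046$, and otherwise the weight $3.5$ gives $\tau_u\ge-0.162+0.176$. In every other case $(k,j)$ is coordinatewise at least one of $(2,0)$, $(1,2)$, $(0,4)$, and the weight $3.5$ gives $\tau_u\ge-0.146+0.149$.

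There remain the regular vertices. For these we use the following weights.
$$
\begin{array}{c|ccccccc}
(k,j)&(0,2)&(1,1)&(2,0)&(0,3)&(1,2)&(2,1)&(3,0)\\
\hline
\beta_u&2.72&3&3&\beta^*&3&3.5&4\\
10^4\tau_u\ge&773&-328&-628&0&-770&-810&0
\end{array}
$$
$$
\begin{array}{c|ccccc}
(k,j)&(0,4)&(1,3)&(2,2)&(3,1)&(4,0)\\
\hline
\beta_u&3&3.5&3.6&3.6&4\\
10^4\tau_u\ge&-913&-977&-379&262&2343
\end{array}
$$
Replace each $\beta_w$ by $2.5$ if its coefficient in $T_u$ is positive, and by $3.6$ if it is negative. For the last type in the table of $\phi_u$, the differences $\phi_u(k)-\phi_u(k+1)$ are positive and increasing. So in that case the sum over $w$ is at least $2.5j(\phi_u(k)-\phi_u(k+1))$ for $k\le3$. We arrive at these bounds.
$$
\begin{array}{l|c|rcl}
\mbox{type}&k&\multicolumn{3}{c}{\mbox{lower bound for }10^4T_u}\\
\hline
(2)&0&773-3.6\cdot210&=&17\\
(1,1)&0&773+2.72\cdot50-2\cdot3.6\cdot115&=&81\\
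(1,1)&1&-328+3\cdot165-3.6\cdot45&=&5\\
(2),\ (1,1)&2&-628+3\cdot210&=&2\\
\hline
(3)&0&&&0\\
(2,1)&0&2.5\cdot104-3.6\cdot(36+31)&=&18.8\\
(2,1)&1&-770+3\cdot140+2.5\cdot140&=&0\\
(1,1,1)&0&2.5\cdot147-3\cdot3.6\cdot34&=&0.3\\
(1,1,1)&1&-770+3\cdot181+2\cdot2.5\cdot46&=&3\\
(2,1),\ (1,1,1)&2&-810+3.5\cdot135+2.5\cdot135&=&0\\
\mbox{any with }d(u)=3&3&&&0\\
\hline
(4)&0&-913+2.5\cdot585&=&549.5\\
\mbox{other, }d(u)=4&0&-913+3\cdot78+4\cdot2.5\cdot69&=&11\\
\mbox{other, }d(u)=4&1&-977+3.5\cdot9+3\cdot2.5\cdot127&=&7\\
\mbox{other, }d(u)=4&2&-379-3.6\cdot118+2\cdot2.5\cdot162&=&6.2\\
\mbox{other, }d(u)=4&3&262-3.6\cdot280+2.5\cdot305&=&16.5\\
\mbox{any with }d(u)=4&4&2343-4\cdot585&=&3
\end{array}
$$
All are nonnegative, and those with $k=0$ are positive except for type $(3)$.
\end{proof}

We now come to the reason for delaying vertices. A fork $v_1=ab_1$, $v_2=ab_2$ is {\em open\/} if $I-a+v_1+v_2$ is independent in $H$, and is {\em closed\/} otherwise. We say that the fork {\em fires\/} at $A$ if one of $v_1,v_2$ is free at $A$ and is delayed by the other. The next lemma shows that a closed fork fires often enough to pay its own debt.

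\begin{lemma}[Fork Lemma]\label{fork}
For every closed fork $f$ there is a function $\gamma_f$ on the subsets of $I$, with $\gamma_f(\emptyset)=0.0052$ and $\gamma_f(I)=0$, such that for every $A$ and all admissible weights,
\begin{equation}\label{forkdrift}
\sum_u\beta_u\Delta_u\gamma_f(A)\le\left\{\begin{array}{ll}1/12&\mbox{if $f$ fires at $A$,}\\0&\mbox{otherwise.}\end{array}\right.
\end{equation}
\end{lemma}
\begin{proof}
Neither $v_1$ nor $v_2$ has a blocker in $I-a$. So $H$ has an edge $\{v_1,v_2\}$, or an edge $\{v_1,v_2,w\}$ with $w\in I-a$. Suppose that $A$ contains $a$ and $b_2$, contains $w$ if there is one, and does not contain $b_1$. Then $v_1$ is free, $v_2$ has exactly one blocker in $A$, and adding $v_1$ gives $v_2$ a second blocker. Hence $f$ fires. The same holds with the indices exchanged.

We will use two consequences of~(\ref{admissible}). If one end of an edge of $M$ is in $A$ and the other is not, then the latter has weight at least $3$. If neither end is in $A$, then both have weight at most $3.6$. In the tables below, $\Sigma$ denotes the left side of~(\ref{forkdrift}).

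First suppose that the edge is $\{v_1,v_2\}$ or that $w\in\{b_1,b_2\}$. In the latter case we may assume $w=b_2$. Put $\gamma_f(A)=0$ if $b_1\in A$, so that $\Sigma=0$ for such $A$. For $b_1\notin A$ we have the following values and bounds.
$$
\begin{array}{c|c|l}
A\cap\{a,b_2\}&10^4\gamma_f(A)&\mbox{upper bound for }10^4\Sigma\\
\hline
\emptyset&52&3.6\cdot52-2.5\cdot37-2.5\cdot42<0\\
\{a\}&89&4\cdot89-3\cdot119<0\\
\{b_2\}&94&3.6\cdot94-3\cdot114<0\\
\{a,b_2\}&208&4\cdot208<10^4/12
\end{array}
$$
In the last row $f$ fires, so~(\ref{forkdrift}) holds.

Now suppose that $w\notin\{b_1,b_2\}$. Put $\gamma_f(A)=0$ if $A$ contains both $b_1$ and $b_2$, and otherwise define $\gamma_f$ by the next table. If $A$ contains neither $b_1$ nor $b_2$, then adding one vertex cannot decrease $\gamma_f$, and so $\Sigma\le0$. If $A$ contains exactly one of them, we have the bounds shown.
$$
\begin{array}{c|c|l}
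A\cap\{a,w\}&10^4\gamma_f(A)&\mbox{upper bound for }10^4\Sigma\\
\hline
\emptyset&52&3.6\cdot52-3\cdot28-2.5\cdot42<0\\
\{a\}&80&4\cdot80-2.5\cdot128=0\\
\{w\}&94&3.6\cdot94-3\cdot114<0\\
\{a,w\}&208&4\cdot208<10^4/12
\end{array}
$$
Again $f$ fires in the last row.
\end{proof}

Let $D(I)$ be the total debt of the selected forks that are open. We can now put the pieces together.

\begin{proposition}\label{one}
Every maximal independent set $I$ satisfies
$$
-\log p(I)\le\lambda n+D(I)-\sum_{v\ {\rm special}}\epsilon_I(v).
$$
If there are no special vertices and equality holds, then $M_I$ is a disjoint union of triple edges.
\end{proposition}
\begin{proof}
For a simple vertex $v$, let $\psi_v(A)$ be $\lambda$, $\alpha$, or $0$ according as $A$ contains none, one, or both of its ends. Define
$$
\Phi(A)=\sum_{u\in I\setminus A}\bigl(\lambda+\phi_u(k_u)\bigr)+\sum_{v\notin I}\psi_v(A)-\sum_f\gamma_f(A),
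$$
where $f$ ranges over the selected closed forks. Then $\Phi(I)\ge0$. The debt of each such fork is at most $\gamma_f(\emptyset)$, so $\Phi(\emptyset)$ is at most the right side of the desired inequality.

We verify~(\ref{drift}) with the weights of Lemma~\ref{vertex}. Let $n_u$ be the number of vertices that delay $u$ at $A$. Each of them has at least two blockers in $I$ and so is special. By Lemma~\ref{special}~(1),
\begin{align}
\Delta_u\Phi(A)\ge{}&\lambda+k_u\alpha+j_u(\lambda-\alpha)+\xi_u+\kappa n_u+\phi_u(k_u)\nonumber\\
&+\sum_w\bigl(\phi_w(k_w)-\phi_w(k_w+\mu_{uw})\bigr)-\sum_f\Delta_u\gamma_f(A),\label{delta}
\end{align}
where $w$ ranges over the neighbors of $u$ in $M$ outside $A$. We also have
\begin{equation}\label{penalty}
\beta_u\bigl(\kappa n_u+\log r_A(u)\bigr)\ge r_A(u)-1.
\end{equation}
This is trivial for $n_u=0$. For $n_u\ge1$ it follows from $\beta_u\le4$ together with
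$$
4\left(\log\tfrac{12}{11}-\kappa\right)=0.0664\ldots<\tfrac1{12},\qquad
4\left(\log\tfrac65-2\kappa\right)=0.1660\ldots<\tfrac16.
$$

Next we bound $R_A$. By Lemma~\ref{special}~(2), there are at most $\sum_u\rho_u$ free special vertices. The number of free simple vertices is exactly $\sum_u(k_u+j_u/2)$. Let $N$ be the number of selected closed forks that fire at $A$. If such a fork fires and $v$ is its free edge, then the fork is at the unique end of $v$ that lies in $A$. So a given $v$ plays this role for at most two forks, and these supply different vertices delaying $v$. Therefore
\begin{equation}\label{total}
R_A\le\sum_u\bigl(r_A(u)+k_u+j_u/2+\rho_u\bigr)-\frac N{12}.
\end{equation}

Substitute~(\ref{delta}), (\ref{penalty}), and~(\ref{total}) into~(\ref{drift}), and collect the terms involving each function $\phi_u$. We find that the left side of~(\ref{drift}) exceeds the right side by at least
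$$
\sum_uT_u+\left(\frac N{12}-\sum_f\sum_u\beta_u\Delta_u\gamma_f(A)\right).
$$
This is nonnegative by Lemmas~\ref{vertex} and~\ref{fork}, and the Potential Lemma gives the inequality. If equality holds then $T_u=0$ for all $u$ when $A=\emptyset$. In the absence of special vertices, Lemma~\ref{vertex} then shows that every vertex of $M$ has type $(3)$.
\end{proof}

\section{Summing over all sets}\label{sec-all}

It remains to pay the debts of the open forks. An open fork in $I$ leads to another maximal independent set that has a special vertex, and we will use the saving of that vertex.

A {\em perfect code\/} in a graph is a set of vertices that meets every closed neighborhood exactly once. Suppose that $Y$ is a perfect code whose vertices have degrees $m_1,\ldots,m_t$. The closed neighborhoods of these vertices partition the graph, and any other perfect code takes one vertex from each part. So all perfect codes of the graph have size $t$, and there are at most $\prod_i(m_i+1)$ of them.

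\begin{lemma}[Exchange Lemma]\label{exchange}
Summing over all maximal independent sets of $H$, we have
$$
\sum_ID(I)\le\sum_I\ \sum_{v\ {\rm special}}\epsilon_I(v).
$$
The inequality is strict if some maximal independent set has a special vertex.
\end{lemma}
\begin{proof}
For each $I$ and each selected open fork $v_1=ab_1$, $v_2=ab_2$ of $M_I$, choose a maximal independent set $I'$ containing $I-a+v_1+v_2$. Since $\{v_1,b_1\}$ is a blocker of $a$, we have $a\notin I'$. Charge the debt of the fork to the pair $(I',a)$. All savings are positive. So it suffices to show that whenever a pair $(I',a)$ is charged, $a$ is special for $I'$ and the total charge is less than $\epsilon_{I'}(a)$.

Suppose that $I$ sends a charge to $(I',a)$, and let $S=I'\setminus I$. No vertex of $S$ has a blocker in $I-a$. Since $a$ is regular for $I$, property ($*$) shows that $S$ consists of edges of $M_I$ at $a$. In particular $2\le|S|\le d(a)\le4$.

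Consider the blockers of $a$ in $I'$. Each meets $S$, because $I$ is independent. None is a singleton $\{x\}$, for then $x\in S$ would have the blocker $\{a\}$ in $I$. They include the disjoint pairs $\{v_1,b_1\}$ and $\{v_2,b_2\}$. So $a$ is special of kind (c) for $I'$. Let $B=B_{I'}(a)$, taken without isolated vertices. For $x\in S$ and $y\in I-a$, the pair $xy$ is an edge of $B$ exactly when $\{a,y\}$ is a blocker of $x$ in $I$. Thus each vertex of $S$ has exactly one neighbor in
$$
Y=V(B)\setminus S,
$$
and $Y$ spans no edge of $B$. In other words, $Y$ is a perfect code of $B$. It contains $b_1$ and $b_2$.

The pair $(I',a)$ determines $B$, and then $Y$ determines $S$ and $I=(I'\setminus S)+a$. So distinct sets $I$ that charge $(I',a)$ give distinct perfect codes of $B$, and the numbers $s=|S|$ and $t=|Y|$ are the same for all of them. The graph $B$ contains $t$ disjoint stars, centered at the vertices of $Y$, whose numbers of edges $m_i\ge1$ sum to $s$.

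The charge from a single $I$ comes from selected forks at $a$ that have both edges in $S$. If $s=2$ there is only one such fork. If $s=3$ and $t=2$ then two edges of $S$ are parallel, so there are at most two. In every case the charge is at most $\phi_a(0)$. This number is at most $0.0147$, and when $s=4$ it equals $0.0078$ because $d(a)=4$. The following table now covers all possibilities, with the last column coming from Lemma~\ref{special}~(3).
$$
\begin{array}{c|c|c|c|c|c}
(s,t)&\mbox{codes}\le&\mbox{charge per code}\le&\mbox{total}\le&B\mbox{ contains}&\epsilon_{I'}(a)>\\
\hline
(2,2)&4&0.0052&0.0208&2K_2&0.023\\
(3,2)&6&0.0104&0.0624&P_3\uplus K_2&0.076\\
(4,2)&9&0.0078&0.0702&P_3\uplus K_2&0.076\\
(3,3)&8&0.0147&0.1176&3K_2&0.118\\
(4,3)&12&0.0078&0.0936&3K_2&0.118\\
(4,4)&16&0.0078&0.1248&4K_2&0.157
\end{array}
$$
In each row the total charge is less than the saving.
\end{proof}

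\begin{proof}[Proof (of Theorem~\ref{main})]
Reducing $H$ preserves $m(H)$ and does not increase $n$. For a reduced hypergraph, inequality~(\ref{amgm}), Proposition~\ref{one}, and the Exchange Lemma give
$$
\log m(H)\le\lambda n,
$$
which is the desired bound. We have seen that $\frac n5\Kt5$ attains it.

Conversely, suppose that equality holds. Then no vertex was deleted in the reduction, and we may assume that $H$ is reduced. By the Exchange Lemma, no maximal independent set has a special vertex. Equality must also hold in Proposition~\ref{one} for every $I$. So every $M_I$ is a disjoint union of triple edges, and every maximal independent set has size $2n/5$.

Fix one such set $I$. Each triple edge of $M_I$, taken together with its two ends, is a set of five vertices of $H$. These sets partition $V$, and we call them blocks. Let $Q=\{a,b,v_1,v_2,v_3\}$ be a block with ends $a$ and $b$. The set $J=I-a+v_1$ is independent and has size $2n/5$, so it is maximal. The other triple edges of $M_I$ are still present in $M_J$. Hence $Q$ forms the remaining triple edge of $M_J$, now with ends $v_1$ and $b$. By repeating this exchange we can make any two vertices of $Q$ the ends. It follows that every triple in $Q$ is an edge of $H$.

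Every maximal independent set therefore has exactly two vertices in each block. There are only $10^{n/5}$ such sets, so all of them are independent. An edge of $H$ other than a triple inside a block would be contained in one of them. Thus $H$ has no other edges, and $H\cong\frac n5\Kt5$.
\end{proof}

\section{Maximum independent sets}\label{sec-maximum}

Let $m'(H)$ be the number of independent sets of $H$ that have the largest possible size. These sets are maximal, so $m'(H)\le m(H)$. The two numbers agree for $\frac n5\Kt5$.

To handle the values of $n$ not divisible by $5$, we use Tur\'an's hypergraph $T$ on seven vertices. Its vertices are split into parts of sizes $3$, $2$, $2$, arranged in a cycle. A triple is an edge if it lies inside one part, or if it has two vertices in one part and one in the next. There are $12$ edges and every set of four vertices contains one, so $m'(T)=\binom73-12=23$. This is also the example promised in the introduction. The unmodified greedy algorithm produces a given triple meeting all three parts with probability
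$$
\frac2{7\cdot6}\left(\frac13+\frac14+\frac14\right)=\frac5{126}<10^{-7/5}.
$$

\begin{theorem}
Let $H$ be a hypergraph of rank at most $3$ with $n\ge1$ vertices. Then $m'(H)\le10^{n/5}$, with equality in exactly the cases given in Theorem~\ref{main}. For every $n\ge4$ there is a $3$-uniform hypergraph $H$ with $n$ vertices such that
$$
m(H)\ge m'(H)>0.9\cdot10^{n/5}.
$$
\end{theorem}
\begin{proof}
The first assertion follows from Theorem~\ref{main} and the remarks above. For the second, take one of $\Kt4$, $\Kt5$, $\Kt6$, $T$, $2\Kt4$ according to the residue of $n$ modulo $5$, and add disjoint copies of $\Kt5$. These five hypergraphs have $6$, $10$, $15$, $23$, and $36$ maximum independent sets. The resulting ratios $m'(H)/10^{n/5}$ are $0.950\ldots$, $1$, $0.946\ldots$, $0.915\ldots$, and $0.904\ldots$.
\end{proof}

We have not determined the exact maximum when $5$ does not divide $n$. Since $m(T)>m(\Kt7)=21$, the extremal hypergraphs are not always disjoint unions of complete ones.

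As with graphs, requiring connectivity does not change the growth rate. Choose a pair in each component of $t\Kt5$, and make each pair into an edge by adding one common new vertex. Of the maximal independent sets of this connected hypergraph, $9^t$ contain the new vertex and $10^t-9^t$ do not. So it has $10^{(n-1)/5}$ of them, where $n=5t+1$.

Finally, Theorem~\ref{main} applies to any property of sets that is defined by forbidding subsets of size at most three. A tournament is transitive exactly when it has no directed triangle. A graph has maximum degree at most one exactly when no three of its vertices span two or more edges. This gives the following.

\begin{corollary}
A tournament with $n$ vertices has at most $10^{n/5}$ maximal transitive subtournaments, or equivalently, minimal feedback vertex sets. A graph with $n$ vertices has at most $10^{n/5}$ maximal induced triangle-free subgraphs, and at most $10^{n/5}$ maximal induced subgraphs of maximum degree at most one.
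\end{corollary}

The tournament problem is due to Moon~\cite{moon}, who proved the bound $1.7170^n$. This was lowered to $1.6740^n$ by Gaspers and Mnich~\cite{gm} and to $1.5949^n$ by Mnich and Teutrine~\cite{mt}, and the corollary improves it further. Both statements about graphs are sharp for disjoint copies of $K_5$. The last of them is a theorem of Tu, Li, and Du~\cite{tld}.

\end{document}
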